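\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cK}{\mathcal{K}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Lower Ricci Curvature and Limit Spaces of Topological Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hupp, Naber and Wang found $4$-rectifiable limits of $6$-manifolds with a lower Ricci bound which are nowhere topological manifolds. We show that such limits already occur when a single dimension collapses, and that their topological dimension can be far smaller than their rectifiable dimension.

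Every complete $X^n$ with $n\geq3$ and $\Ric>\lambda$ is approximated by $n$-rectifiable spaces $X_\eps$ in which every nonempty open set has covering dimension $2$ and infinitely generated second homology. The space $X_\eps$ is a limit of $(n+1)$-manifolds with $\Ric>\min\{\lambda,-\eps\}$, and of $(n+2)$-manifolds with $\Ric>\lambda$. If $n\geq5$ and $X$ is closed and simply connected, then $X_\eps$ is homeomorphic to the two-dimensional universal Menger compactum. We also construct metrics with $\Ric>1$ on each sphere $S^N$, $N\geq5$, whose limit is contractible, locally contractible and nowhere a manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin by recalling what is known about the topology of measured Gromov-Hausdorff limits
\begin{equation}\label{e:limit}
(M_j^N,g_j,\nu_j,p_j)\to(Z,d,\nu,p)\,,\qquad \Ric_{g_j}\geq\lambda\,,\qquad \nu_j=\frac{dv_{g_j}}{\Vol(B_1(p_j))}\,.
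\end{equation}
By the work of Cheeger-Colding \cite{CC97,CC00} and Colding-Naber \cite{CN12}, the limit is $k$-rectifiable for a unique $k\leq N$. Its Hausdorff dimension may exceed $k$, as Pan-Wei showed \cite{PW22}. If $k=N$, then an open dense subset of $Z$ is a topological manifold \cite{CC97}. If $k=1$, then all of $Z$ is a manifold, possibly with boundary \cite{Hon13,KL16}. Bru\`e-Deng recently proved the same for $k=2$ \cite{BD26}.

The first limits without any manifold points are due to Hupp-Naber-Wang \cite{HNW}. They blow up a dense set of points in a $4$-manifold and realize the result as a limit of $6$-manifolds. Zhou \cite{Zho24} treated every $k\geq3$ by removing a dense family of balls. In \cite{Zho26} he showed that for $k\geq6$ the approximating manifolds can all be diffeomorphic to $X^k\times S^2$, which answers \cite[Question 1.1]{HNW}. These constructions all use the curvature of a collapsing sphere of dimension at least two, so that $N\geq k+2$. In each of them, every open subset of the limit has infinitely generated homology.

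\subsection{Main Results on Topological Structure}

Our first theorem collapses only a circle, and it lowers the topological dimension of the limit as far as possible. We write $\dim$ for covering dimension and $\fM^2$ for the two-dimensional universal Menger compactum. Manifolds are connected, and they have no boundary unless we say so.

\begin{theorem}\label{t:main}
Let $(X^n,g_X)$ be complete, with $n\geq3$ and $\Ric>\lambda\in\R$. For every $\eps>0$ there is a metric space $X_\eps$ such that:
\begin{enumerate}
\item $d_{GH}(X,X_\eps)<\eps$.
\item $X_\eps$ is $n$-rectifiable and has Hausdorff dimension $n$.
\item $X_\eps$ is a Gromov-Hausdorff limit of complete manifolds $M_j^{n+1}$ with $\Ric>\min\{\lambda,-\eps\}$, and also of complete manifolds $M_j^{n+2}$ with $\Ric>\lambda$.
\item Every nonempty open $U\subseteq X_\eps$ has $\dim U=2$, and the image of $H_2(U)\to H_2(X_\eps)$ has infinite rank. In particular, $U$ is not a manifold.
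\item If $n\geq5$, then $X_\eps$ is locally homeomorphic to $\fM^2$. If in addition $X$ is closed and simply connected, then $X_\eps$ is homeomorphic to $\fM^2$.
\end{enumerate}
\end{theorem}

The case $n=4$ contains \cite[Theorem 1.1]{HNW}. When $\lambda<0$, the circle collapse in (3) keeps the bound $\lambda$ once $\eps\leq|\lambda|$. When $\lambda\geq0$, it gives only $\Ric>-\eps$ for a general $X$; positively curved examples are in Theorem \ref{t:positive}.

Hupp-Naber-Wang also asked whether bounded homology of the limit itself forces a manifold structure \cite[Question 1.2]{HNW}. Global homology can be killed by passing to a cone, so the substantial case is that of a limit which is also locally contractible. The answer remains negative there.

\begin{theorem}\label{t:anr}
Suppose that $X$ in Theorem \ref{t:main} is closed and $n\geq4$. Then there is a space $X'_\eps$ satisfying (1)--(3) such that:
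\begin{enumerate}
\item[(a)] In each of the two sequences in (3), the manifolds are closed and mutually diffeomorphic.
\item[(b)] $X'_\eps$ is a compact absolute neighborhood retract, hence locally contractible. It is homotopy equivalent to $X\setminus\{pt\}$.
\item[(c)] No nonempty open subset of $X'_\eps$ is a manifold.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:positive}
For each $n\geq3$, there are closed manifolds $M_j^{n+1}$ with $\Ric>1$ whose limit satisfies (2) and (4) of Theorem \ref{t:main}. For $n\geq5$, this limit is homeomorphic to $\fM^2$.

For each $n\geq4$, there are metrics with $\Ric>1$ on the standard sphere $S^{n+1}$ whose limit is $n$-rectifiable, contractible, locally contractible and nowhere a manifold.
\end{theorem}

Taking products with shrinking tori and using the positive results recalled above, we obtain the complete list of dimensions in which the manifold structure can fail.

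\begin{corollary}
There is a $k$-rectifiable limit \eqref{e:limit} of $N$-manifolds without any manifold point if and only if $3\leq k<N$.
\end{corollary}

The new cases are $N=k+1$, beginning with $4$-manifolds that collapse to dimension three.

\begin{remark}
The value $2$ in Theorem \ref{t:main}(4) is optimal. Let $Z$ be a limit with $\dim Z\leq1$. Every embedded circle is a retract of $Z$, by (Q2) in Section \ref{ss:quoted}, and so is not null-homotopic. Since $Z$ is semi-locally simply connected \cite{Wan24}, small balls contain no circles. Small geodesic triangles are therefore tripods, so all tangent cones are trees and $k\leq1$.
\end{remark}

The main tool is a way of removing a thin tube around an \emph{arbitrary} framed submanifold of codimension at least three while keeping the Ricci bound. For points and $S^2$ fibers this is the operation of \cite{Zho24}. Reiser-Tripaldi \cite{RT24} proved a related weighted surgery theorem along round, totally geodesic spheres.

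Several ingredients have predecessors. The inductive scheme and the use of a small cone deficit come from \cite{HNW}. Our gluing block is a perturbation of the Riemannian Schwarzschild metric, which Anderson \cite{And92} used for surgery along collapsing circles. Searle-Wilhelm \cite{SW15} gained curvature near a submanifold by a $C^1$-small conformal change depending on the distance to it. We use a conformal factor that is only H\"older continuous, and this allows us to erase the first-order geometry of the submanifold. The final closing step is in the spirit of Perelman's doubling \cite{Per97}.

Our examples have no upper Ricci bound, and the $4$-manifolds among them have unbounded topology. This leaves the following open.

\begin{question}
Can a limit \eqref{e:limit} be nowhere a manifold if $|\Ric_{g_j}|$ is uniformly bounded? Can this happen if all $M_j$ are diffeomorphic to one closed $4$-manifold?
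\end{question}

\section{Geometric Outline of Construction}

Our limits will be intersections of closed sets $X=Y_0\supseteq Y_1\supseteq\cdots$, where $Y_{j+1}$ is $Y_j$ with a tube removed. New tubes will run into the boundary left by old ones. To handle the resulting corners, we keep the metric symmetric under reflection in the boundary.

\begin{definition}[Chamber]
A \emph{chamber} is a connected manifold with corners $Y^n$, with an atlas of charts into $\R^{n-l}\times[0,\infty)^l$ whose transition maps extend to diffeomorphisms intertwining the reflections in the boundary hyperplanes. We require $\partial Y$ to be a finite union of compact embedded faces, possibly disconnected, with distinct hyperplanes through a point belonging to distinct faces.

A function, tensor or submanifold is \emph{even} if in each chart it extends smoothly and invariantly under these reflections.
\end{definition}

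The faces of an even metric are totally geodesic and meet orthogonally.

\begin{definition}[Admissibility]
Let $\lambda,\mu\in\R$. A triple $(Y,g,f)$ is \emph{admissible} if $g$ is a complete even metric on the chamber $Y$, the function $f>0$ is smooth up to the boundary and equals $1$ outside a compact set, and
\begin{equation}\label{e:adm}
\Ric_g-\frac{\nabla^2f}{f}>\lambda g\,,\qquad -\frac{\Delta f}{f}>\mu\,.
\end{equation}
We do not require $f$ to be even. We write $d$ for the length metric of $g$ and put $\nu=f\,dv_g$.
\end{definition}

\begin{definition}[Core]
A \emph{core} is a compact even submanifold $\Sigma\subseteq Y$ of codimension $c\geq3$, together with an even orthonormal frame of its normal bundle.
\end{definition}

The normal exponential map identifies a neighborhood of a core with $\Sigma\times B^c_{r_0}$. The reflections act on the first factor only. We write $(y,x)$ for these coordinates and $r=|x|$.

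Fix an admissible triple $(Y_0,g_0,f_0)$. Once $(Y_j,g_j,f_j)$ has been built, we may choose \emph{any} core $\Sigma_j\subseteq Y_j$, \emph{any} neighborhood of it, and \emph{any} $\eps_j\in(0,1)$. The Inductive Lemmas \ref{l:step2} and \ref{l:step3} then give the following.

\begin{enumerate}
\item[(I1)] The triple $(Y_{j+1},g_{j+1},f_{j+1})$ is admissible, and $Y_{j+1}=Y_j\setminus\{r<\rho_j\}$ for some $0<\rho_j\leq\eps_j/2$. Nothing changes outside the chosen neighborhood.
\item[(I2)] On $Y_{j+1}$ we have $d_{j+1}\geq(1-\eps_j)d_j$ and $|d_{j+1}-d_j|\leq\eps_j$.
\item[(I3)] The total variation satisfies $\|\nu_{j+1}-\nu_j\|\leq\eps_j$.
\item[(I4)] For $q=1,2$ there is a complete manifold $M_j^{n+q}$, with $\Ric>\min\{\lambda,\mu\}$ if $q=1$ and $\Ric>\lambda$ if $q=2$. There is a $2^{-j}$-Gromov-Hausdorff map $\pi_j:M_j\to Y_j$ such that $\|c_j^{-1}(\pi_j)_*dv-\nu_j\|<2^{-j}$ for some $0<c_j<2^{-j}$. If $Y_j$ is compact, then $M_j$ is diffeomorphic to $\partial(Y_j\times D^{q+1})$ with corners rounded.
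\end{enumerate}

We first deduce the theorems from these properties, and then state the three steps of the construction.

\subsection{The Limit Space}\label{ss:limit}

Put $E_j=\sum_{l\geq j}\eps_l$. We always arrange that $E_0<\frac1{10}\min\{1,\eps,\nu_0(Y_0)\}$. By (I2), $d_j\leq2d_l$ on $Y_l$ whenever $j\leq l$.

On $Y_\infty=\bigcap_jY_j$, the metrics $d_j$ converge uniformly to a metric $d_\infty\geq d_0/2$. Since $d_\infty$ is continuous, it induces the subspace topology of the closed set $Y_\infty\subseteq Y_0$. Given a point of $Y_j$, push it radially out of each successive tube. This gives a Cauchy sequence whose limit lies in $Y_\infty$, at $d_j$-distance at most $E_j$ from the starting point. Hence
\[
d_{GH}(Y_j,Y_\infty)\leq2E_j\,,
\]
and by (I4) both sequences $M_j$ converge to $Y_\infty$.

By (I3), the measures $\nu_j$ converge in total variation to a nonzero measure $\nu_\infty$. It is concentrated on $Y_\infty$ and absolutely continuous with respect to $dv_{g_0}$. By (I4), it is the limit measure of the $M_j$, up to normalization.

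Let $k$ be the rectifiable dimension of $Y_\infty$. The inclusion $Y_\infty\to Y_0$ is Lipschitz and $\nu_\infty\ll dv_{g_0}$, so $k\geq n$. The sequence $M_j^{n+1}$ collapses, so (Q1) of Section \ref{ss:quoted} gives $k\leq\dim_HY_\infty\leq n$.

The triple $(X,g_X,1)$ is admissible with $\mu=-\eps$. Starting from it, we have proved (1)--(3) of Theorem \ref{t:main} for every choice of cores. It remains to choose the cores so as to control the topology.

\subsection{Proving Theorem \ref{t:main} given the Inductive Spaces}\label{ss:proof1}

Consider the continuous maps $Y_0\to\R^3$ that equal $e_1$ outside a compact set. Choose a sequence $\psi_j$ of them such that every tail is uniformly dense among them.

Using an even partition of unity, approximate $\psi_j|_{Y_j}$ by an even smooth map that equals $e_1$ outside a compact set. Then subtract a small regular value, which exists by Sard's theorem in the reflected charts. We obtain an even map $\varphi_j:Y_j\to\R^3$ with $|\varphi_j-\psi_j|<2^{-j-1}$ and with $0$ as a regular value.

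Set $\Sigma_j=\varphi_j^{-1}(0)$, framed by orthonormalizing the gradients of the components of $\varphi_j$. This is a core of codimension three. If it is empty, we change nothing at this stage. In either case, $\varphi_j$ has no zero on $Y_{j+1}$.

\smallskip
\textbf{(Upper bound on the dimension):} Let $K\subseteq Y_\infty$ be compact. Any map $K\to\R^3$ extends to a map on $Y_0$ that equals $e_1$ outside a compact set. It is therefore a uniform limit of maps $\varphi_j|_K$, and these omit $0$. By (Q2) we get $\dim K\leq2$, and hence $\dim Y_\infty\leq2$.

\smallskip
In the other direction, two-dimensional objects survive all of the removals.

\begin{lemma}\label{l:push}
Let $P$ be a compact polyhedron with $\dim P\leq2$, and let $\alpha:P\to Y_j$ be continuous. Then $\alpha$ is homotopic in $Y_j$ to a map $\alpha':P\to Y_\infty$ such that $d_0(\alpha,\alpha')\leq2E_j$ and $\alpha'=\alpha$ on $\alpha^{-1}(Y_\infty)$.
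\end{lemma}

\begin{proof}
Put $\alpha_j=\alpha$, and suppose that $\alpha_l:P\to Y_l$ has been defined. On $A=\alpha_l^{-1}\{r\leq\rho_l\}$ write $\alpha_l=(y,x)$. The map $x$ sends $\alpha_l^{-1}\{r=\rho_l\}$ into the sphere $S^2_{\rho_l}$. By (Q2), this restriction extends to a map $\tilde x:A\to S^2_{\rho_l}$.

Let $\alpha_{l+1}$ equal $(y,\tilde x)$ on $A$ and $\alpha_l$ elsewhere. It takes values in $Y_{l+1}$. The linear homotopy in the $x$ variable joins it to $\alpha_l$, with tracks of $d_0$-diameter at most $2\eps_l$. Both the maps and the concatenated homotopies converge uniformly.
\end{proof}

\textbf{(Second homology):} Let $U\subseteq Y_\infty$ be a neighborhood of a point $p$. Choose $R$ such that $B_{2R}(p)\cap Y_\infty\subseteq U$, where balls are taken in $d_0$.

Infinitely many of the tubes $Y_j\setminus Y_{j+1}$ meet $B_R(p)$. Otherwise $B_R(p)\cap Y_\infty$ would be a nonempty open subset of some $Y_j$, and would have dimension $n>2$.

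For each such $j$, choose a fiber $\{y\}\times\bar B^3_{\rho_j}$ that meets $B_R(p)$. Its boundary sphere lies in $Y_{j+1}$. Apply Lemma \ref{l:push} in $Y_{j+1}$ to push this sphere to a map $\sigma_j:S^2\to Y_\infty$. For large $j$ the image of $\sigma_j$ lies in $U$.

On the fiber, $\varphi_j$ has exactly one zero, and this zero is nondegenerate. For $i<j$, the map $\varphi_i$ has no zero on the fiber. None of these maps vanishes on $Y_{j+1}$, where the homotopy takes place. Therefore
\[
\deg\Big(\frac{\varphi_j}{|\varphi_j|}\circ\sigma_j\Big)=\pm1\,,\qquad
\deg\Big(\frac{\varphi_i}{|\varphi_i|}\circ\sigma_j\Big)=0\quad\text{for } i<j\,.
\]
The classes $[\sigma_j]$ are thus linearly independent in $H_2(Y_\infty)$. Moreover, the compact set $\sigma_j(S^2)\subseteq U$ has an essential map to $S^2$, so $\dim U\geq2$ by (Q2). This proves (4).

\smallskip
\textbf{(The Menger property):} We verify the hypotheses of Bestvina's theorem (Q3).

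Given $p\in Y_\infty$ and $R>0$, choose $j$ with $2E_j<R$. Then choose a contractible neighborhood $O\subseteq B_R(p)$ of $p$ in $Y_j$. A map $S^i\to O\cap Y_\infty$ with $i\leq1$ extends over the disc in $O$. By Lemma \ref{l:push}, it also extends in $B_{2R}(p)\cap Y_\infty$. So $Y_\infty$ is $LC^1$. The same lemma with $j=0$ shows that $Y_\infty$ is simply connected if $Y_0$ is.

Now let $n\geq5$. To obtain the disjoint discs property we impose one more restriction on the $\eps_j$. Fix a sequence $\gamma_j$ in $C(D^2,Y_0)^2$, every tail of which is dense. At stage $j$, before choosing $\eps_j$, pick a pair $\gamma'_j\in C(D^2,Y_j)^2$ with disjoint images such that
\[
d_0(\gamma_j,\gamma_j')\leq d_0\big(\gamma_j,C(D^2,Y_j)^2\big)+2^{-j}\,.
\]
Such a pair exists by general position in the interior of $Y_j$. Require $4E_j$ to be smaller than the distance between the two images. This puts only finitely many conditions on each $\eps_l$.

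Lemma \ref{l:push} now moves $\gamma_j'$ to a pair $\gamma''_j$ in $Y_\infty$ whose images are still disjoint. If $\gamma\in C(D^2,Y_\infty)^2$ and $\gamma_j\to\gamma$ along a subsequence, then $\gamma_j''\to\gamma$ along the same subsequence. So (Q3) applies, and (5) follows. \qed

\subsection{Proving Theorems \ref{t:anr} and \ref{t:positive}}

Let $n\geq4$, and consider the $(n-2)$-dimensional join
\[
\cK=\{3\text{ points}\}*\{3\text{ points}\}*\Delta^{n-4}\,.
\]
It embeds piecewise linearly in $\R^n$, because the graph $K_{3,3}$ embeds in $\R^3$.

It does not embed topologically in $\R^{n-1}$, by the standard deleted join argument \cite[Chapter 5]{Mat03}. Indeed, its deleted join is $S^1*S^1*S^{n-4}=S^n$ with the antipodal involution. An embedding $e:\cK\to\R^{n-1}$ would give the odd map
\[
tx\oplus(1-t)y\mapsto\big(2t-1,\ te(x)-(1-t)e(y)\big)\in\R^n\setminus\{0\}\,,
\]
contradicting the Borsuk-Ulam theorem.

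\begin{proof}[Proof of Theorem \ref{t:anr}]
Start from $(X,g_X,1)$ and take one point as the first core. The resulting chamber $Z_0$ is $X$ minus an open ball. We build chambers $Z_k$ in rounds, each consisting of two removals.

Distances are measured in $d_0$. Put $\ell_k=2^{1-k}\operatorname{diam}X$, and assume that every point of $Z_k$ is within $\ell_k$ of $\partial Z_k$.

First choose finitely many copies of $\cK$ in the interior of $Z_k$, so that every ball of radius $\ell_k$ centered in $Z_k$ contains one. We call these copies \emph{protected}. All later modifications will avoid them.

Next choose a finite $\ell_{k+1}$-dense set $P$ in the interior of $Z_k$, disjoint from all protected copies chosen so far. Join each $p\in P$ to $\partial Z_k$ by an embedded arc of diameter less than $2\ell_k$. Since $1+(n-2)<n$, we can take the arcs disjoint from one another and from the protected copies. We also take them to be geodesic near both ends, and to meet $\partial Z_k$ only at an endpoint, orthogonally and away from the corners.

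Apply (I1) to the core $P$, using neighborhoods so small that the arcs are radial in them. What remains of the arcs is an even submanifold of codimension $n-1\geq3$. A parallel normal frame along it is even, so it is a core. Apply (I1) to this core, and call the result $Z_{k+1}$. Every point of $Z_{k+1}$ is within $\ell_{k+1}$ of the removed set $P$, hence of $\partial Z_{k+1}$.

For each $p\in P$ we have removed a ball, together with a tube joining it to the boundary. The closure of their union is an $n$-cell meeting $\partial Z_k$ in an $(n-1)$-disc. For thin tubes these cells are disjoint and have diameter less than $3\ell_k$. This has two consequences.

First, $Z_{k+1}$ and $Z_k$ are diffeomorphic after rounding corners. By (I4), the manifolds associated with the $Z_k$ are mutually diffeomorphic, which proves (a).

Second, $Z_k$ strongly deformation retracts onto $Z_{k+1}$ with tracks of diameter less than $3\ell_k$. Since $\sum\ell_k<\infty$, these homotopies concatenate to a strong deformation retraction of $Z_0$ onto $X'_\eps=\bigcap Z_k$. A retract of a compact manifold with boundary is an absolute neighborhood retract, so (b) holds.

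Finally, suppose that an open set $U\subseteq X'_\eps$ is homeomorphic to $\R^l$. It contains a protected copy of $\cK$, so $l\geq n$. By invariance of domain, $l=n$ and $U$ is open in $X$. This is impossible, because every point of $X'_\eps$ is a limit of removed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:positive}]
Let $Y_0=\{z\geq0\}$ be a hemisphere of the unit sphere $S^n$, where $z$ is a linear coordinate. Put $f_0=(1+z)^{1/2}$. From $\nabla^2z=-zg_0$ and $|\nabla z|^2=1-z^2$ we get
\[
\nabla^2f_0\leq0\,,\qquad -\frac{\Delta f_0}{f_0}=\frac{2nz+1-z}{4(1+z)}\geq\frac14\,.
\]
So this triple is admissible with $\lambda=\mu=\frac15$. After rescaling, we may take $\lambda=\mu=1$.

Sections \ref{ss:limit} and \ref{ss:proof1}, applied to this triple, give the first assertion. For the second, run the preceding proof with $Z_0=Y_0$. The limit is then a retract of a disc, and the approximating manifolds are diffeomorphic to $\partial(D^n\times D^2)=S^{n+1}$.
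\end{proof}

\subsection{Step 1: The Gluing Block}

The model for a cross section of a tube is an end that looks like a slightly sharp cone times a circle. It terminates in a totally geodesic boundary of the base, along which the circle still has positive length.

\begin{lemma}[Inductive Step 1]\label{l:step1}
Let $c\geq3$. There are arbitrarily small $\tau>0$ for which one can find smooth functions $h,v:[0,\infty)\to(0,\infty)$, and constants $b,C_\tau>0$, with the following properties. Here $a=(1+\tau)^{-1/2}$.
\begin{enumerate}
\item $h$ extends to a smooth even function, and $h(0)=1$, $h''>0$, $h'<1$, $hh''+(h')^2\geq\frac13$.
\item $0\leq v'/v\leq C_\tau/h$ and $v\leq1$.
\item The metric $ds^2+h^2g_{S^{c-1}}+v^2d\theta^2$ has $\Ric\geq0$.
\item For $s\geq2$ we have $(h')^2=a^2-bh^{2-c}$ and $v=h'/a$.
\end{enumerate}
\end{lemma}

\subsection{Step 2: Removing a Tube}

The second step inserts a small copy of the block along a core. Nothing is assumed about the curvature of the core, its second fundamental form, or the behavior of $f$ along it.

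\begin{lemma}[Inductive Step 2]\label{l:step2}
Let $(Y,g,f)$ be admissible, let $\Sigma$ be a core with a neighborhood $V$, and let $0<\eps<1$. Then there is $0<\rho\leq\eps/2$ such that $Y'=Y\setminus\{r<\rho\}$ is a chamber carrying an admissible triple $(Y',g',f')$, with the same $\lambda$ and $\mu$. This triple agrees with $(Y,g,f)$ outside $V$, and
\[
d'\geq(1-\eps)d\,,\qquad|d'-d|\leq\eps\,,\qquad\|\nu'-\nu\|\leq\eps\,.
\]
\end{lemma}

\subsection{Step 3: Constructing $M_j$}

The last step closes up the fibers near the boundary. Its output is not fed back into the induction, so it may break the reflection symmetry.

\begin{lemma}[Inductive Step 3]\label{l:step3}
Let $(Y,g,f)$ be admissible, let $q\in\{1,2\}$, and let $\eps>0$. Then there are a complete manifold $M^{n+q}$ and a map $\pi:M\to Y$ with all the properties in (I4), with $\eps$ in place of $2^{-j}$.
\end{lemma}

\section{Preliminaries}

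\subsection{Ricci Curvature of Warped Products}

The Ricci tensor of $g+w^2g_{S^q}$ is block diagonal. Its base block and its eigenvalue on the fiber are
\begin{equation}\label{e:warp}
\Ric_g-q\frac{\nabla^2w}{w}\,,\qquad(q-1)\frac{1-|\nabla w|^2}{w^2}-\frac{\Delta w}{w}\,.
\end{equation}
In particular, \eqref{e:adm} says that $\hat g=g+f^2d\theta^2$ satisfies
\begin{equation}\label{e:adm2}
\Ric_{\hat g}>\lambda g+\mu f^2d\theta^2\,.
\end{equation}

\subsection{A Conformal Estimate}

The next lemma is the source of positive curvature in Step 2. Its gain is of larger order than $r^{-1}$ as $r\to0$, and all our errors will be $O(r^{-1})$.

\begin{lemma}\label{l:conformal}
Let $G$ be a metric in dimension $m\geq3$. Let $0<r\leq1$ be a smooth function satisfying
\begin{equation}\label{e:hess}
|dr|^2\leq2\,,\qquad r\nabla^2r\geq-\frac{G}{20m}\,,\qquad r\Delta r\geq\frac13\,.
\end{equation}
Put $\beta=1-\frac1{20m}$ and $u=-\tau r^\beta$, where $0<\tau\leq\frac1{40m}$. Then
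\[
\Ric_{e^{2u}G}\geq\Ric_G+\frac{\tau}{10}\,r^{\beta-2}G\,.
\]
\end{lemma}

\begin{proof}
With $\psi=r^\beta$, the formula for a conformal change reads
\[
\Ric_{e^{2u}G}-\Ric_G=\tau\big((m-2)\nabla^2\psi+(\Delta\psi)G\big)+(m-2)\tau^2\big(d\psi^2-|d\psi|^2G\big)\,.
\]
We have $\nabla^2\psi=\beta r^{\beta-2}\big(r\nabla^2r-(1-\beta)dr^2\big)$. The first term is therefore at least
\[
\tau\beta r^{\beta-2}\Big(\frac13-\frac{m-2}{20m}-\frac{2(m-1)}{20m}\Big)G\geq\frac{11}{60}\tau\beta r^{\beta-2}G\,.
\]
The second term is at least $-2m\tau^2\beta r^{\beta-2}G\geq-\frac1{20}\tau\beta r^{\beta-2}G$. Since $\beta\geq\frac34$, the estimate follows.
\end{proof}

\subsection{Results on Dimension}\label{ss:quoted}

We have used the following results.

\begin{enumerate}
\item[(Q1)] \cite{CC97,CC00,CN12}. For a limit \eqref{e:limit} there is an integer $k$ such that $\nu$-almost all of $Z$ is covered by countably many sets, each bi-Lipschitz to a subset of $\R^k$, on which $\nu\ll\mathcal H^k$. If $\Vol(B_1(p_j))\to0$, then $\dim_HZ\leq N-1$.
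\item[(Q2)] \cite[Chapters III and VI]{HW41}. A separable metric space $K$ has $\dim K\leq l$ if and only if every map from a closed subset of $K$ to $S^l$ extends to $K$. For compact $K$, this holds if and only if every map $K\to\R^{l+1}$ is a uniform limit of maps omitting $0$. If $\dim K<l$, every map $K\to S^l$ is null-homotopic. A countable union of closed sets of dimension at most $l$ has dimension at most $l$.
\item[(Q3)] \cite{Bes88}. A locally compact separable metric space is locally homeomorphic to $\fM^2$ if it has dimension $2$, is $LC^1$, and has the disjoint discs property. Here $LC^1$ means that every neighborhood of a point contains a smaller one such that maps of $S^0$ and $S^1$ into the smaller one contract in the larger. The disjoint discs property means that any two maps of $D^2$ can be uniformly approximated by maps with disjoint images. If the space is also compact, connected and simply connected, then it is homeomorphic to $\fM^2$.
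\end{enumerate}

\section{Step 1: The Gluing Block}

We prove Lemma \ref{l:step1}. Fix $a_0\in(\frac9{10},1)$, and let $h_0$ be the even solution of
\[
h_0''=\tfrac{c-2}{2}a_0^2h_0^{1-c}\,,\qquad h_0(0)=1\,.
\]
Then $(h_0')^2=a_0^2(1-h_0^{2-c})$. The pair $(h,v)=(h_0,h_0')$ describes a Schwarzschild metric with a cone deficit, and its circle vanishes at $s=0$. We perturb it so that $v(0)>0$.

\subsection{Step 1.1: The Warping Functions}

Fix a smooth function $\chi\geq0$ that equals $1$ on $[0,\frac54]$ and $0$ on $[\frac74,\infty)$. For small $\eta>0$ we solve
\begin{equation}\label{e:ode}
v''=-(c-1)\frac{h''}{h}v\,,\qquad vh''-v'h'=\eta\chi\,.
\end{equation}
The pair $(h_0,h_0')$ solves this system when $\eta=0$.

On $[0,1]$ take $h=h_0$. Let $v$ solve the first equation with $v(0)=\eta/h_0''(0)$ and $v'(0)=h_0''(0)$. The left side of the second equation is the Wronskian of the two solutions $v$ and $h_0'$ of the first equation. It is therefore constant, and equal to $\eta$.

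On $[1,2]$, continue $(h,v)$ as a solution of \eqref{e:ode}, which is a regular system as long as $h,v>0$. As $\eta\to0$, the pair $(h,v)$ converges smoothly on $[0,2]$ to $(h_0,h_0')$. For small $\eta$ we thus have $h''>0$, $v'>0$ and $v>0$ on $[0,2]$.

For $s\geq2$, the second equation says that $h'/v$ is constant. The first then says that $h^{c-1}h''$ is constant. So the solution exists for all $s$ and satisfies
\begin{equation}\label{e:first}
(h')^2=a^2-bh^{2-c}\,,
\end{equation}
where $(a,b)\to(a_0,a_0^2)$ as $\eta\to0$. Take $\eta$ so small that $\frac9{10}<a<1$ and $b>0$. Since $a_0$ may be arbitrarily close to $1$, the number $\tau=a^{-2}-1$ may be arbitrarily small.

Multiply $v$ by a constant so that $v=h'/a$ for $s\geq2$. This proves (4). It also proves (2), because $v$ increases to $1$ and $v'/v=h''/h'=O(h^{1-c})$ at infinity.

Any solution of \eqref{e:first} with $b>0$ and $h''=\frac{c-2}2bh^{1-c}$ satisfies
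\begin{equation}\label{e:ids}
hh''+(h')^2\geq\frac{a^2}2\,,\qquad(c-2)\big(1-(h')^2\big)-2hh''=(c-2)(1-a^2)\,.
\end{equation}
This applies to $h$ on $[2,\infty)$, and to $h_0$ with $a_0$ in place of $a$. By the convergence on $[0,2]$, for small $\eta$ the first expression is everywhere at least $\frac13$ and the second is everywhere positive. In particular, (1) holds.

\subsection{Step 1.2: The Ricci Curvature}

By \eqref{e:ode} we have $vh''\geq v'h'$. The Ricci eigenvalues in the radial, circle and sphere directions are, respectively,
\begin{align*}
-(c-1)\frac{h''}h-\frac{v''}v&=0\,,\\
-\frac{v''}v-(c-1)\frac{h'v'}{hv}&=(c-1)\frac{vh''-v'h'}{hv}\geq0\,,\\
(c-2)\frac{1-(h')^2}{h^2}-\frac{h''}h-\frac{h'v'}{hv}&\geq\frac{(c-2)(1-(h')^2)-2hh''}{h^2}>0\,.
\end{align*}
This proves (3), and completes the proof of Lemma \ref{l:step1}. \qed

\section{Step 2: Removing a Tube}

We prove Lemma \ref{l:step2}. We work with $\hat g=g+f^2d\theta^2$ in dimension $m=n+1$, and we choose parameters in the order
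\[
r_0\,,\quad r_1\,,\quad\tau\,,\quad r_2\,,\quad\rho\,.
\]
Each is small in terms of those before it, and $\tau$ is one of the values given by Lemma \ref{l:step1}.

Take $r_0<\eps/100$ such that the tube $T=\{r\leq r_0\}$ lies in $V$. Constants $C$ and terms $O(\cdot)$ depend only on $g$, $f$, $\Sigma$ and $T$. Constants $C_\tau$ may also depend on the block. Neither kind depends on $r_2$ or $\rho$. Fix a smooth cutoff $0\leq\chi\leq1$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

Put $F=f|_\Sigma$, and define
\[
G_0=g_\Sigma+|dx|^2+F(y)^2d\theta^2\,,\qquad G_\infty=G_0+\tau\,dr^2\,,\qquad k=\hat g-G_0\,.
\]
The tensor $k$ is smooth and vanishes at $x=0$. In the coordinates $(y,x,\theta)$ we therefore have $k=O(r)$, while $\partial k$ and $\partial^2k$ are bounded.

Let $h_\rho(s)=\rho h(s/\rho)$ and $v_\rho(s)=v(s/\rho)$. Using $r=h_\rho(s)$ to identify $s\geq0$ with $r\geq\rho$, define
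\[
G_\rho=g_\Sigma+ds^2+h_\rho^2g_{S^{c-1}}+F^2v_\rho^2\,d\theta^2\,.
\]
By Lemma \ref{l:step1}(4), $G_\rho\to G_\infty$ smoothly on compact subsets of $\{r>0\}$ as $\rho\to0$. Now set
\begin{equation}\label{e:G}
G=\begin{cases}
\hat g+\tau\big(1-\chi(r/r_1)\big)dr^2&\text{if } r\geq2r_2\,,\\
G_\infty+\chi(r/r_2)\,k&\text{if } r_2\leq r\leq2r_2\,,\\
G_\rho+\chi(2r/r_2)(G_\infty-G_\rho)&\text{if } \rho\leq r\leq r_2\,.
\end{cases}
\end{equation}
With $\beta$ as in Lemma \ref{l:conformal}, our final metric is
\[
G'=e^{2u}G\,,\qquad u=-\tau\big(1-\chi(r/r_1)\big)r^\beta\,.
\]

This metric has the form $g'+(f')^2d\theta^2$, and it agrees with $\hat g$ for $r\geq2r_1$. Give $Y'$ its smooth structure near the new face $\{r=\rho\}$ by using $s$ as the normal coordinate. Then $Y'$ is a chamber.

The metric $g'$ is even across the new face, because $h$ is even. It is even across the old faces, because it is built from the even objects $g$, $g_\Sigma$ and $x$, and does not involve $f$. The function $f'$ is positive and smooth up to the boundary. It remains to verify \eqref{e:adm2} and the estimates on distances and measures.

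\subsection{Step 2.1: The Outer Region}

Write $\hat g=dr^2+\hat g_r$. Since $k=O(r)$ and $\partial k=O(1)$, the Hessian $S$ of $r$ in the metric $\hat g$ satisfies
\[
S=r^{-1}\Pi+O(1)\,.
\]
Here $\Pi$ is the orthogonal projection onto the tangent spaces of the spheres $S^{c-1}$ in the normal fibers. The Gauss equation gives
\[
\Ric_{\hat g_r}=(\tr S)S-S^2+O(1)=(c-2)r^{-2}\Pi+O(r^{-1})\geq-Cr^{-1}\hat g_r\,.
\]

On $2r_2\leq r\leq r_1$ we have $G=(1+\tau)dr^2+\hat g_r$. This change of metric leaves the components $\Ric(\partial_r,\cdot)$ unchanged. In the directions tangent to the level sets of $r$, it multiplies all terms containing $r$-derivatives by $(1+\tau)^{-1}$. In those directions we therefore have
\[
\Ric_G=\frac{\Ric_{\hat g}+\tau\,\Ric_{\hat g_r}}{1+\tau}\,.
\]
It follows that $\Ric_G\geq\Ric_{\hat g}-C\tau r^{-1}G$.

We also have $\nabla_G^2r=(1+\tau)^{-1}S$. So \eqref{e:hess} holds once $r_1$ is small, uniformly in small $\tau$. Lemma \ref{l:conformal} now gives
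\[
\Ric_{G'}\geq\Ric_{\hat g}+\tau\Big(\frac{r^{\beta-2}}{10}-\frac Cr\Big)G\geq\Ric_{\hat g}\,,
\]
provided that $r_1^{\beta-1}\geq10C$. This condition does not involve $\tau$.

On this region $G'=(1+O(\tau))\hat g$, and \eqref{e:adm2} holds for $\hat g$ with a positive margin on the compact set $T$. Thus \eqref{e:adm2} holds for $G'$ when $\tau$ is small.

On $r_1\leq r\leq2r_1$, the metric $G'$ converges smoothly to $\hat g$ as $\tau\to0$. So \eqref{e:adm2} holds there as well. We now fix $\tau$ and the corresponding block.

\subsection{Step 2.2: The Inner Region}

We claim that on $\rho\leq r\leq2r_2$ the metric $G$ satisfies \eqref{e:hess} and
\begin{equation}\label{e:inner}
\Ric_G\geq-C_\tau r^{-1}G\,,
\end{equation}
provided that $r_2$ is small and $\rho$ is small in terms of $r_2$. We check three ranges of $r$.

\smallskip
\textbf{(The range $r_2\leq r\leq2r_2$):} The metric $G_\infty$ is the product of $g_\Sigma+F^2d\theta^2$ with a cone of nonnegative Ricci curvature. Hence
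\begin{equation}\label{e:cone}
\Ric_{G_\infty}\geq-CG_\infty\,,\qquad r\nabla^2_{G_\infty}r\geq0\,,\qquad r\Delta_{G_\infty}r=\frac{c-1}{1+\tau}\,.
\end{equation}
In our coordinates, $\partial G_\infty=O(r^{-1})$ and $\partial^2G_\infty=O(r^{-2})$. The perturbation $e=\chi(r/r_2)k$ satisfies
\[
e=O(r)\,,\qquad\partial e=O(1)\,,\qquad\partial^2e=O(r^{-1})\,.
\]
It therefore changes the Christoffel symbols by $O(1)$, the Ricci tensor by $O(r^{-1})$, and the tensor $r\nabla^2r$ by $O(r)$. The claim follows in this range for small $r_2$.

\smallskip
\textbf{(The range $r_2/2\leq r\leq r_2$):} Here $G\to G_\infty$ smoothly as $\rho\to0$. The claim follows from \eqref{e:cone}.

\smallskip
\textbf{(The range $\rho\leq r\leq r_2/2$):} Here $G=G_\rho$. Apply \eqref{e:warp} to the product base, with warping function $Fv_\rho$. The Ricci tensor is a sum of three terms:
\begin{itemize}
\item the nonnegative Ricci tensor of the rescaled block;
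\item a bounded term depending only on $g_\Sigma$ and $F$;
\item the mixed term $-(dF\otimes dv_\rho+dv_\rho\otimes dF)/(Fv_\rho)$.
\end{itemize}
The mixed term has norm at most $C_\tau/r$, by Lemma \ref{l:step1}(2). This proves \eqref{e:inner}.

The eigenvalues of $\nabla^2r$ are $h_\rho''$, then $(h_\rho')^2/h_\rho$ with multiplicity $c-1$, then $h_\rho'v_\rho'/v_\rho$, and $0$ along $\Sigma$. All of them are nonnegative. Moreover $|dr|=h_\rho'<1$ and
\[
r\Delta r\geq h_\rho h_\rho''+(h_\rho')^2\geq\tfrac13\,.
\]
So \eqref{e:hess} holds, and the claim is proved.

\smallskip
Combining the claim with Lemma \ref{l:conformal}, we obtain
\[
\Ric_{G'}\geq\Big(\frac{\tau}{10}r^{\beta-2}-\frac{C_\tau}r\Big)G>\big(|\lambda|+|\mu|\big)G'
\]
on $\rho\leq r\leq2r_2$, once $r_2$ is small in terms of $\tau$. Thus $(Y',g',f')$ is admissible.

\subsection{Step 2.3: Distances and Measures}

Since $h'<1$, the base of $G_\rho$ dominates $g_\Sigma+|dx|^2$. It follows from \eqref{e:G} that $g'\geq e^{-2\tau}(1-Cr_2)g$. Hence $d'\geq(1-\eps')d$, where $\eps'$ is as small as we wish. We take $\eps'\leq\eps$ with $\eps'\operatorname{diam}_dT\leq\eps$. This gives $d\leq d'+\eps$ on $T\cap Y'$.

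For the reverse inequality we place one more restriction on $r_1$. Choose a finite set $\mathcal N\subseteq\{r=r_0\}$ that is $r_0$-dense for the intrinsic metric of this hypersurface. Join each pair of points of $\mathcal N$ by a path that avoids $\Sigma$ and whose length exceeds their distance by at most $r_0$. This is possible because $c\geq2$. Take $r_1<r_0/2$ so small that these finitely many paths avoid $\{r\leq2r_1\}$.

The part of a radial segment lying in $\{r\leq2r_2\}$ has $g'$-length at most $C_\tau r_2$. So for small $r_2$, every point of $T\cap Y'$ is within $3r_0$ of $\mathcal N$ in both metrics. It follows that $d'\leq d+13r_0$ on $T\cap Y'$.

For an arbitrary pair of points in $Y'$, cut a minimizing path for either metric at its first and last points in $T$. The two metrics agree outside $T$, so $|d'-d|\leq\eps$ on all of $Y'$.

Finally, $\nu$ and $\nu'$ agree outside $\{r\leq2r_1\}$. Each of them gives this set mass at most $Cr_1^c+C_\tau r_2^c$. So $\|\nu'-\nu\|\leq\eps$ for small $r_1$ and $r_2$. This completes the proof of Lemma \ref{l:step2}. \qed

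\section{Step 3: Closing the Fibers}

We prove Lemma \ref{l:step3}. Put $w=f^{1/q}$. Since $q\nabla^2w/w\leq\nabla^2f/f$, we have
\begin{equation}\label{e:lin}
q\nabla^2w<w(\Ric_g-\lambda g)\,,\qquad\text{and}\qquad\Delta w<-\mu w\ \text{ if }q=1\,.
\end{equation}
These inequalities are linear in $w$. If $\partial Y$ is empty, then \eqref{e:warp} shows that $g+\delta^2w^2g_{S^q}$ has the required properties for small $\delta$. We therefore assume that $Y$ has boundary.

\subsection{Step 3.1: A Strictly Convex Subdomain}

Let $t_i$ be the distance to the face $F_i$, defined on a thin collar of it. By evenness, along $F_i$ we have $\nabla^2t_i=0$, and $\langle\nabla t_i,\nabla t_l\rangle=0$ for $l\neq i$. Let $\xi$ be a cutoff with small support that equals $1$ near $0$, and put
\[
\omega=-\sum_i\xi(t_i)t_i\,,\qquad W=\sum_i\xi(t_i)\nabla t_i\,.
\]
Along $F_i$ we have $\langle\nabla\omega,\nabla t_i\rangle=-1$ and $Wt_i=1$.

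Replace $g$ by $e^{2\eta\omega}g$, with $\eta>0$ small. This preserves \eqref{e:lin}, and it changes distances and measures arbitrarily little. The new Hessian of $t_i$ on $TF_i$ is $-\eta$ times the old metric. For large $L$, the function $u_i=t_i-Lt_i^2$ thus satisfies $\nabla^2u_i<0$ and $Wu_i\geq\frac12$ on a collar of $F_i$.

Choose a smooth convex function $\zeta$ with $\zeta(0)=2$, with $\zeta'<0$ on $[0,1)$, and with $\zeta=0$ on $[1,\infty)$. For small $\sigma>0$ put
\[
H=1-\sum_i\zeta(u_i/\sigma)\,,\qquad\Omega=\{H\geq0\}\,,
\]
where each summand is extended by zero beyond its collar.

Then $H<0$ on $\partial Y$. Wherever $H<1$, we have $\nabla^2H<0$ and $WH>0$. So $\Omega$ is a smooth manifold with boundary, obtained from $Y$ by rounding corners. By compactness there is $\kappa>0$ such that $\nabla^2H\leq-\kappa g$ on $\{H\leq\frac12\}$.

\subsection{Step 3.2: The Warping Function}

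On $\{0<H\leq\frac12\}$ we have
\[
\frac{\nabla^2\sqrt H}{\sqrt H}\leq-\frac{\kappa}{2H}\,g\,.
\]
So $\sqrt H$ satisfies \eqref{e:lin} on $\{0<H\leq h_1\}$ for some $h_1>0$. Choose $A$ so large that $A\sqrt H\geq2w$ on $\{H\geq h_1\}$.

Let $\vartheta$ be a smooth, concave, nondecreasing function with $\vartheta(t)=t$ for $t\leq\frac12$ and $\vartheta=1$ for $t\geq2$. Define
\[
\hat w=\Phi(w,A\sqrt H)\,,\qquad\Phi(p_1,p_2)=p_1\,\vartheta(p_2/p_1)\,.
\]
The function $\Phi$ is concave, homogeneous of degree one, and nondecreasing in each variable. Hence
\[
\hat w=\Phi_1w+\Phi_2A\sqrt H\,,\qquad\nabla^2\hat w\leq\Phi_1\nabla^2w+\Phi_2A\nabla^2\sqrt H\,.
\]
It follows that $\hat w$ satisfies \eqref{e:lin} on all of $\{H>0\}$. It equals $w$ on $\{H\geq h_1\}$, and it equals $A\sqrt H$ near $\partial\Omega$.

\subsection{Step 3.3: The Manifold $M$}

For small $\delta>0$, consider the hypersurface
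\[
M=\big\{(y,z)\in\Omega\times\R^{q+1}:|z|=\delta\hat w(y)\big\}
\]
with its induced metric, and let $\pi$ be the projection to $Y$. Near $z=0$ it is a regular level set of $\Psi=|z|^2-\delta^2A^2H$. So $M$ is smooth, complete and without boundary. For compact $Y$, it is diffeomorphic to $\partial(\Omega\times D^{q+1})$ with corners rounded.

Choose $0<h_2<\frac12$ such that $\hat w=A\sqrt H$ on $\{0\leq H\leq h_2\}$. Over this set,
\[
\nabla^2\Psi\geq2|dz|^2+\kappa\delta^2A^2g\,,\qquad|\nabla\Psi|^2=\delta^2A^2\big(4H+\delta^2A^2|\nabla H|^2\big)\,.
\]
For small $\delta$, every principal curvature is thus at least $\kappa\delta^2A^2/|\nabla\Psi|$. The largest is at least $2/|\nabla\Psi|$, because each tangent space of $M$ contains a nonzero vector of $\R^{q+1}$. The Gauss equation gives
\[
\Ric_M\geq\frac{2\kappa}{4H+\delta^2A^2|\nabla H|^2}-C\,,
\]
where $C$ depends only on the curvature of $g$ near the boundary. If we first shrink $h_2$ and then $\delta$, this exceeds $|\lambda|+|\mu|$.

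Over $\{H\geq h_2\}$, the metric of $M$ is the warped product
\[
\big(g+\delta^2d\hat w^2\big)+\delta^2\hat w^2g_{S^q}\,.
\]
Its base metric equals $g$ outside a compact set, and converges smoothly to $g$ as $\delta\to0$. By \eqref{e:warp} and \eqref{e:lin}, for small $\delta$ the base block of $\Ric_M$ exceeds $\lambda$. The fiber eigenvalue exceeds $\mu$ if $q=1$, and tends uniformly to $+\infty$ if $q=2$. This proves the Ricci bounds.

We next compare distances. The map $\pi$ is $1$-Lipschitz, and its fibers have diameter $O(\delta)$. The flow of $W$ for time $2\sigma$ maps $Y$ into $\{H=1\}$. It moves points by $O(\sigma)$, is $(1+O(\sigma))$-Lipschitz, and is the identity outside a fixed compact set.

The function $\hat w$ has bounded variation along the flow lines in $\Omega$, since it is monotone along them where $H\leq h_2$. Their lifts to $M$ therefore have length $O(\sigma)+o(1)$ as $\delta\to0$. Pushing a minimizing path of $Y$ by this flow and lifting it, we see that the distortion of $\pi$ is also $O(\sigma)+o(1)$. The image $\Omega$ is $O(\sigma)$-dense in $Y$.

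Finally,
\[
\frac{\pi_*dv_M}{\delta^q\,\Vol(S^q)}=\hat w^q\sqrt{1+\delta^2|\nabla\hat w|^2}\;dv_g\quad\text{on }\Omega\,.
\]
As $\delta\to0$, this converges in total variation to $\hat w^q\,dv_g$, because $\hat w|\nabla\hat w|$ is bounded. The density $\hat w^q$ is at most $f$, and equals $f$ outside the collars of width $O(\sigma)$. Choosing $\eta$, then $\sigma$, and then $\delta$ small completes the proof of Lemma \ref{l:step3}. \qed

\end{document}
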